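\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rem}[tm]{Remark}
\newtheorem{ex}[tm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Xr}{X^{\mathrm{reg}}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}
\begin{center}
\textsc{\textbf{\LARGE The Ricci-flat desingularizations of a Calabi-Yau variety}}
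\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} Let $X$ be a projective Calabi-Yau variety with arbitrary canonical singularities, carrying its singular Ricci-flat metric in any Kähler class. We determine the smooth Ricci-flat spin manifolds that are Gromov-Hausdorff close to $X$. Suppose that the spin structures agree on the regular part of $X$, which is automatic if that part is simply connected. Then every such manifold is Kähler, it is a crepant resolution of a small flat deformation of $X$, and its Kähler class is numerically close to that of $X$. Conversely, every Calabi-Yau manifold of this kind is close to $X$. It follows that only finitely many diffeomorphism types occur near $X$, that none of the nearby metrics has generic holonomy, and that the existence of a spin Ricci-flat desingularization is an algebraic question. Nothing is assumed about tangent cones, bubbles or rates of convergence.

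\tableofcontents

\section{Introduction}
\subsection{Overview}
Yau's theorem \cite{Yau} provides a Ricci-flat metric in each Kähler class of a compact Kähler manifold with trivial canonical bundle. Eyssidieux-Guedj-Zeriahi \cite{EGZ} extended it to projective varieties $X$ with canonical singularities. Algebraic geometry knows two operations that improve the singularities of $X$ and keep the canonical bundle trivial:
\begin{itemize}
\item a \textbf{crepant resolution} $\phi:M\to X$, that is, a resolution with $K_M=\phi^*K_X$;
\item a \textbf{flat deformation} of $X$, called a smoothing when the nearby fibers are smooth.
\end{itemize}
They can be combined, by deforming first and then resolving the singularities that remain.

Both operations produce smooth Ricci-flat metrics converging to the singular one. This was shown by Tosatti \cite{To}, Ruan-Zhang \cite{RuZ}, Rong-Zhang \cite{RZ} and Song \cite{So}. At isolated conical singularities, where the limit is described by Hein-Sun \cite{HS}, much more is known: Arezzo-Spotti \cite{AS} obtained the metrics on resolutions by gluing, and Benabida \cite{Be} found complete asymptotic expansions for natural families of resolutions and of smoothings.

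This paper is about the inverse problem: \emph{does every smooth Ricci-flat manifold close to $X$ come from these two operations?} There are two ways in which the answer could be negative. First, a nearby Ricci-flat metric might not be Kähler. Whether a compact simply connected Ricci-flat manifold can have generic holonomy is an old question \cite{Besse}, and desingularization is a natural place to look for an example, for instance on the non-Kähler small resolutions of a nodal threefold. Second, a nearby Kähler metric might have no algebraic relation to $X$. The theory of Donaldson-Sun \cite{DS} gives such a relation when the Kähler classes are integral, but the classes on a resolution converge to the boundary of the Kähler cone and are not of this kind.

The answer is known in several neighboring situations. When $X$ is smooth, nearby Ricci-flat metrics keep their special holonomy, by Wang \cite{Wa91}, Dai-Wang-Wei \cite{DWW} and Ammann-Kröncke-Weiss-Witt \cite{AKWW}. For K3 surfaces, the orbifold limits and their neighborhoods are described by the period map \cite{KT,An92}. In the non-compact Kähler setting, Kronheimer \cite{Kr} and Conlon-Hein \cite{CH} showed that asymptotically conical Calabi-Yau manifolds are crepant resolutions of deformations of their cones. For Einstein orbifolds with isolated singularities there are obstructions to desingularization \cite{Bi,MV,Oz,Yao}, and LeBrun-Ozuch \cite{LO} proved a Kähler rigidity theorem in real dimension four, for positive Einstein constant and under a hypothesis on the bubbles.

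We solve the inverse problem for spin manifolds, in every dimension and for all canonical singularities. The result can be seen as a compact counterpart of the Conlon-Hein classification in which neither the Kähler condition nor the conical structure is assumed.

\subsection{Main results}
\begin{defi}
A \textbf{Calabi-Yau variety} is a normal complex projective variety $X$ of dimension $n\ge3$ with canonical singularities, such that $K_X\cong\OO_X$ and $H^1(X,\OO_X)=H^2(X,\OO_X)=0$.
\end{defi}

Fix such an $X$ and a Kähler class on it. The class is a positive combination of ample classes, because $H^2(X,\OO_X)=0$. Passing to powers of the corresponding line bundles, we get an embedding
$$X\subset\PP:=\PP^{N_1}\times\cdots\times\PP^{N_r}$$
with the following properties. The class is represented by a positive combination $\omega_\PP$ of the Fubini-Study forms. Each of the $r$ projections embeds $X$. For $L:=\OO(1,\dots,1)$, the restriction $H^0(\PP,L^k)\to H^0(X,L^k)$ is onto for all $k\geq 0$. For a rational class one can take $r=1$.

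Let $\omega=\omega_\PP+dd^cu$, with $u$ bounded, be the Ricci-flat Kähler metric of \cite{EGZ}. We write $g$ for the Riemannian metric on $\Xr$, $\overline X$ for the metric completion of $(\Xr,g)$, and $V:=\int_X\omega_\PP^n$.

Suppose that closed connected Ricci-flat manifolds $(M_i,g_i)$ of real dimension $2n$ converge to $\overline X$ in the Gromov-Hausdorff sense. By \cite{An90} and \cite[Theorems 3.1 and 7.3]{CC97}, they do not collapse and the convergence is smooth on $\Xr$. That is, there are an exhaustion $U_i\Subset\Xr$ and open embeddings $F_i:U_i\to M_i$ which realize the convergence and satisfy $F_i^*g_i\to g$ in $C^\infty_{loc}$. Our only hypothesis is topological.
\begin{itemize}
\item\textbf{Assumption S:} The $M_i$ are spin, and the $F_i$ can be chosen to pull back their spin structures to the one defined by the $SU(n)$-structure of $\Xr$.
\end{itemize}
If $H^1(\Xr,\Z/2)=0$, then $\Xr$ has a single spin structure, and Assumption S just says that the $M_i$ are spin.

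\begin{main}\label{A}
Let $(M_i,g_i)$ be closed Ricci-flat $2n$-manifolds which converge to $\overline X$ and satisfy Assumption S. For $i$ large the following hold.
\begin{enumerate}
\item The metric $g_i$ is Kähler for a complex structure $J_i$ which makes $M_i$ a projective manifold with trivial canonical bundle. On $\Xr$, the $J_i$ converge smoothly to the complex structure of $X$.
\item There is a holomorphic map $\phi_i:M_i\to\PP$ which is a crepant resolution of its image $X_i$, and $[X_i]\to[X]$ in the Hilbert scheme $\Hilb(\PP)$.
\item The Kähler forms $\omega_i$ satisfy
\begin{equation}\label{num}
\int_{M_i}\omega_i^p\wedge\phi_i^*\omega_\PP^{n-p}\longrightarrow V\qquad\text{for }p=0,\dots,n.
\end{equation}
\end{enumerate}
\end{main}

The pure resolutions are the case $X_i=X$, and the smoothings are the case $M_i=X_i$. The conditions in Theorem \ref{A} are also sufficient.

\begin{main}\label{B}
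Let $[X_i]\to[X]$ in $\Hilb(\PP)$, let $\phi_i:M_i\to X_i$ be projective crepant resolutions, and let $\omega_i$ be Ricci-flat Kähler metrics on $M_i$ satisfying \eqref{num}. Then $(M_i,\omega_i)$ converges to $\overline X$ in the Gromov-Hausdorff sense.
\end{main}

\begin{main}\label{C}
Suppose that $H^1(\Xr,\Z/2)=0$.
\begin{enumerate}
\item There is $\varepsilon>0$ such that the closed Ricci-flat spin $2n$-manifolds within distance $\varepsilon$ of $\overline X$ are all Calabi-Yau and fall into finitely many diffeomorphism types.
\item The space $\overline X$ is a limit of closed Ricci-flat spin $2n$-manifolds if and only if $[X]$ is a limit in $\Hilb(\PP)$ of varieties which admit a projective crepant resolution.
\end{enumerate}
\end{main}

\begin{rem}\hfill
\begin{itemize}
\item Parts 2 and 3 of Theorem \ref{A} appear to be new even for manifolds $M_i$ that are known to be Calabi-Yau. For integral Kähler classes they follow from \cite{DS}, with $M_i=X_i$.
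\item Theorem \ref{B} is known for the resolutions of a fixed variety and for one-parameter polarized smoothings \cite{RZ,So}. We allow the variety, the resolution and the class to vary together, and part of our proof follows \cite{RZ}.
\item One should not expect to prove part 1 of Theorem \ref{A} one bubble at a time. Special holonomy at infinity does not force special holonomy: Chi \cite{Chi} found complete Ricci-flat metrics of generic holonomy asymptotic to a $G_2$ cone.
\end{itemize}
\end{rem}

The proof of Theorem \ref{A} never looks inside the region where the singularities form. It has four stages.
\begin{enumerate}
\item The inclusion $\Xr\subset\PP$ is Lipschitz, so it extends to uniformly Lipschitz maps $f_i:M_i\to\PP$. With these we approximate the powers of $\omega$ by closed forms on $M_i$.
\item The parallel spinors of $\Xr$ give small Dirac eigenvalues on $M_i$. Pairing an eigenspinor with the closed forms shows that the relevant eigenvalues are exactly zero. This gives the Kähler structure.
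\item We make the line bundles $f_i^*\OO(k_1,\dots,k_r)$ holomorphic. We have neither a sign nor a pointwise bound for the resulting curvature, but first order estimates for Dirac operators take the place of both.
\item As in \cite{DS}, we transplant holomorphic sections from $X$ to $M_i$. They define the map $\phi_i$.
\end{enumerate}

\subsection{Examples}
\begin{ex}
Let $X\subset\PP^{n+1}$ be a hypersurface of degree $n+2$ with canonical singularities and $\operatorname{codim}X^{\mathrm{sing}}\ge3$. A general surface section is smooth and simply connected, so $\Xr$ is simply connected by the Lefschetz theorem. Therefore the Ricci-flat spin manifolds near $\overline X$ are precisely the projective crepant resolutions of nearby hypersurfaces, with Kähler classes as in \eqref{num}. The singularities need not be isolated, and their tangent cones may have singular links.
\end{ex}

\begin{ex}
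A quintic threefold with at most $15$ nodes is factorial \cite{Che}. As it is also terminal, it has a projective crepant resolution only if it is smooth. Hence, if $X$ is a quintic with between $1$ and $15$ nodes, every Ricci-flat spin manifold near $\overline X$ is a smooth quintic. In particular the small resolutions of $X$ carry no Ricci-flat metric near $\overline X$.

Now let $X$ be the quintic with $16$ nodes containing a plane which is considered in \cite{Be}. A nearby quintic with a projective crepant resolution either is smooth or keeps all $16$ nodes. So the only manifolds that occur are the smooth quintic and projective small resolutions of $16$-nodal quintics, which are the two kinds treated in \cite{Be}.
\end{ex}

\begin{ex}
Let $n=3$. A $\mathbb Q$-factorial terminal crepant model of $X$ is smoothable \cite{NS}, and its contraction to $X$ deforms with it \cite[Proposition 11.4]{KM92}. By Theorem \ref{B}, every Calabi-Yau threefold with canonical singularities is a limit of smooth ones.

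This fails in higher dimension. Let $E$ be the elliptic curve with an automorphism of order three, and let $X=E^6/\Z_3$. Then $H^1(\Xr,\Z/2)=0$. The singularities are terminal and $\mathbb Q$-factorial, and they are rigid by \cite{Schl}. By Theorem \ref{C}, a whole neighborhood of $\overline X$ contains no Ricci-flat spin $12$-manifold.
\end{ex}

\subsection{Future work}
We do not know whether Assumption S can be dropped. Its failure is what makes Page's proposal for desingularizing $T^4/\Z_2$ difficult to analyze, see \cite{Oz2}. Our argument also says nothing about Einstein metrics with a small negative Einstein constant. Finally, Theorem \ref{A} singles out the families for which it makes sense to ask for asymptotic expansions. It would be interesting to extend the expansions of \cite{Be} to those that mix the two operations.

\subsection{Organization of the paper}
Section \ref{prel} collects background material. In Section \ref{ext} we extend maps and closed forms from $\Xr$ to $M_i$. Part 1 of Theorem \ref{A} is proved in Section \ref{kahler}, and parts 2 and 3 in Section \ref{contr}. Section \ref{conv} contains the proofs of Theorems \ref{B} and \ref{C}.

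\section{Preliminaries}\label{prel}
We write $m=2n$, $dd^c=\sqrt{-1}\partial\db$, $\Delta=-d^*d$, and $\|\cdot\|$ for $L^2$ norms. Constants $C,c>0$ never depend on the index $i$.

\subsection{Calabi-Yau varieties}
\begin{lm}\label{variety}\hfill
\begin{enumerate}
\item We have $\omega\ge c\,\omega_\PP$ on $\Xr$, and $\int_{\Xr}\omega^p\wedge\omega_\PP^{n-p}=V$ for all $p$.
\item There is no non-zero parallel form of type $(0,1)$ or $(0,2)$ on $\Xr$.
\item There are $\zeta_j\in C_c^\infty(\Xr,[0,1])$, equal to $1$ on any given compact set for $j$ large, with $\|d\zeta_j\|\to0$.
\item A bounded smooth function on $\Xr$ with constant Laplacian is constant.
\end{enumerate}
\end{lm}
\begin{proof}
The inequality in 1 is \cite[Theorem 1.1]{CCHSTT}, and the equalities hold because $u$ is bounded. The conjugate of a parallel $(0,p)$-form is holomorphic, so it extends to a resolution $\tilde X$ by \cite{GKKP}. Since canonical singularities are rational, $h^{p,0}(\tilde X)=h^p(X,\OO_X)=0$ for $p=1,2$. This gives 2.

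For 3, choose sections $s_a$ of a power of $L$ whose common zero set in $X$ is $X^{\mathrm{sing}}$, scaled so that $w:=\log\sum|s_a|^2\le0$. By 1, $\Delta w\ge-C$. Multiplying by the compactly supported function $\max(w+2j,0)$ and integrating gives $\int_{\{w>-2j\}}|dw|^2\le Cj$. Take $\zeta_j=\kappa(w/j)$, where $\kappa=0$ on $(-\infty,-2]$ and $\kappa=1$ on $[-1,0]$.

In 4 we may assume that the function $v$ is non-negative and subharmonic. Then $\int\zeta_j^2|dv|^2\le4\int v^2|d\zeta_j|^2\to0$.
\end{proof}

\subsection{Ricci-flat manifolds}\label{ricci}
Let $M$ be a closed Ricci-flat $m$-manifold whose diameter is bounded above and whose volume is bounded below. The following standard estimates hold with constants depending only on these bounds and on $m$. A bar denotes the mean value.
\begin{itemize}
\item[(R1)] Balls of radius $\delta\le1$ have volume at least $c\delta^m$.
\item[(R2)] $\|v-\bar v\|_{L^{2m/(m-2)}}\le C\|dv\|$.
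\item[(R3)] If $\Delta v\le1$, then $\bar v\le\min v+C$. This is the lower bound for the Green function \cite{BM}.
\item[(R4)] If $h\ge0$ and $\gamma_{xy}$ denotes a minimizing geodesic from $x$ to $y$, then
$$\int_{M\times M}\Big(\int_{\gamma_{xy}}h\Big)dx\,dy\le C\int_Mh .$$
This is the segment inequality \cite[Theorem 2.11]{CC96}.
\end{itemize}
To obtain diameter bounds, we use the linear volume growth theorem of Calabi and Yau in the following form.
\begin{itemize}
\item[(R5)] If a ball of radius $R$ in a closed Ricci-flat $m$-manifold contains a fraction $c$ of the volume, then the diameter is at most $C(m,c)R$.
\end{itemize}

\subsection{Spinors}
We refer to \cite{LM}. Let $e_1,\dots,e_m$ be a local orthonormal frame, and let $D=\sum e_a\cdot\nabla_a$ be the Dirac operator. For a $p$-form $\eta$, Clifford multiplication satisfies
\begin{equation}\label{cliff}
\eta\cdot e_a=(-1)^p(e_a\wedge\eta+e_a\lrcorner\,\eta).
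\end{equation}
On a Ricci-flat manifold $D^2=\nabla^*\nabla$. After twisting by a Hermitian line bundle with a unitary connection, this holds up to an endomorphism bounded by a multiple of the curvature of the line bundle.

In the presence of a parallel $SU(n)$-structure, the spinor bundle is $\Lambda^{0,*}$ and $D=\sqrt2(\db+\db^*)$. We write $\one$ for the parallel spinor $1\in\Lambda^{0,0}$. Its stabilizer in $\mathrm{Spin}(2n)$ is $SU(n)$. Let $\Pi$ be the projection onto $\Lambda^{0,0}$. Clifford multiplication by $\omega$ acts by different scalars on the different $\Lambda^{0,q}$, so $\Pi$ is a polynomial in this operator. Hence $\Pi$ is Clifford multiplication by a $U(n)$-invariant form, which is a linear combination of $1,\omega,\dots,\omega^n$.

\begin{lm}\label{stokes}
Let $\psi$ be a spinor and $\eta$ a form on a closed spin manifold. Suppose either that $d\eta=0$ and $\eta_a:=e_a\wedge\eta$, or that $d^*\eta=0$ and $\eta_a:=e_a\lrcorner\,\eta$. Then
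$$\int\sum_a\Big(\langle\eta_a\cdot\nabla_a\psi,\psi\rangle+\langle\eta_a\cdot\psi,\nabla_a\psi\rangle\Big)=0.$$
\end{lm}
\begin{proof}
The divergence of $\sum_a\langle\eta_a\cdot\psi,\psi\rangle e_a$ equals the integrand plus $\langle d\eta\cdot\psi,\psi\rangle$ in the first case, and the integrand minus $\langle d^*\eta\cdot\psi,\psi\rangle$ in the second.
\end{proof}

\begin{lm}\label{moser}
Let $M$ be as in Section \ref{ricci}. Let $P$ be the operator $d+d^*$ on $1$-forms or, if $M$ is spin, the Dirac operator twisted by a line bundle with curvature bounded by $A$. If $|P\psi|\le A|\psi|+B$ pointwise for a constant $B$, then
$$\sup|\psi|\le C(\|\psi\|+B),$$
where $C$ depends only on $A$, $m$ and the bounds on the diameter and the volume.
\end{lm}
\begin{proof}
We may assume $B>0$. Put $v=(|\psi|^2+B^2)^{1/2}$, so that $|dv|\le|\nabla\psi|$ and $|P\psi|\le Cv$. In both cases $P^*P-\nabla^*\nabla$ is a bounded endomorphism. Pairing it, applied to $\psi$, with $v^{2p-2}\psi$ for $p\ge1$ gives
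$$(2p-1)\int v^{2p-2}|dv|^2\le\int v^{2p-2}\Big(|P\psi|^2+(2p-2)|dv||P\psi|+Cv^2\Big).$$
Therefore $\|d(v^p)\|\le Cp\|v^p\|$, and Moser iteration with (R2) finishes the proof.
\end{proof}

\section{Extension of maps and closed forms}\label{ext}
In Sections \ref{ext} to \ref{contr}, $(M_i,g_i)$ is a sequence as in Theorem \ref{A}. We identify $U_i$ with $F_i(U_i)$. Thus a compact subset of $\Xr$ is a subset of $M_i$ for $i$ large, and compactly supported objects are extended to $M_i$ by zero. Assumption S allows us to identify the spinor bundles of $g$ and $g_i$ over $U_i$, in such a way that the connections and the Clifford multiplications converge smoothly \cite{BG}.

\subsection{Convergence of sections}
\begin{lm}\label{small}
For each $\delta>0$ there is a compact set $K\subset\Xr$ such that, for $i$ large, $\vol(M_i\setminus K)\le\delta$ and $K$ is $\delta$-dense in $M_i$.
\end{lm}
\begin{proof}
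The functions $\zeta_j$ equal $1$ on a fixed ball, so (R2) gives $\|1-\zeta_j\|_{L^2(M_i)}\le C\|d\zeta_j\|$. Take $K=\operatorname{supp}\zeta_j$ with $j$ large. The density follows from (R1).
\end{proof}

Let $\sigma_i$ be tensors or spinors on $M_i$, and let $\sigma\in L^2(\Xr)$. We say that $\sigma_i\to\sigma$ \textbf{weakly} if $\|\sigma_i\|$ is bounded and the convergence is weak in $L^2_{loc}(\Xr)$. We say that $\sigma_i\to\sigma$ \textbf{strongly} if the convergence holds in $L^2_{loc}(\Xr)$ and $\|\sigma_i\|\to\|\sigma\|$. We use the following facts without further comment.
\begin{itemize}
\item The inner product of a strongly and a weakly convergent sequence converges to the inner product of the limits.
\item By Lemma \ref{small}, a sequence which converges in $L^2_{loc}(\Xr)$ and is bounded in $L^q(M_i)$ for some $q>2$ converges strongly.
\item If $\|\sigma_i\|+\|\nabla\sigma_i\|\le C$, then a subsequence converges strongly. This follows from the previous point, Kato's inequality, (R2) and Rellich's theorem.
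\end{itemize}

\subsection{Maps to \texorpdfstring{$\PP$}{P}}
\begin{pr}\label{maps}
There are smooth maps $f_i:M_i\to\PP$ with $|df_i|\le C$ which, on any given compact subset of $\Xr$, agree with the inclusion for $i$ large.
\end{pr}
\begin{proof}
Embed $\PP$ in a Euclidean space. By Lemma \ref{variety}, the inclusion $\Xr\to\PP$ is Lipschitz for the distance $d$ of $g$. Let $K\subset\Xr$ be compact, and let $d_i$ be the distance of $M_i$. For $i$ large, $d_i\ge d/2$ on $K\times K$. For nearby points this follows from the convergence of the metric tensors, and for the other pairs from the uniform convergence of the distances.

By McShane's theorem, the inclusion extends from $K$ to a map from $M_i$ to the Euclidean space, with a Lipschitz constant independent of $K$ and $i$. If $K$ is large, Lemma \ref{small} shows that this map takes values in a small tubular neighborhood of $\PP$. We smooth it, keeping it unchanged on a slightly smaller compact set, and project it to $\PP$. Finally we let $K$ increase slowly with $i$.
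\end{proof}

\subsection{Powers of the Kähler form}
\begin{lm}\label{lip}
The potential $u$ has bounded gradient with respect to $g$.
\end{lm}
\begin{proof}
The function $h=\Delta u$ is bounded by Lemma \ref{variety}. Put $h_i=\zeta_{j(i)}h$, where $j(i)\to\infty$ slowly, and solve $\Delta v_i=h_i-\bar h_i$ on $M_i$ with $\bar v_i=0$. By (R2), $\|dv_i\|\le C$. Lemma \ref{moser}, applied to $dv_i$, gives $|dv_i|\le C$. So a subsequence of $v_i$ converges on $\Xr$ to a bounded function $v$ with bounded gradient, and $\Delta(v-u)$ is constant. By Lemma \ref{variety}, $v-u$ is constant.
\end{proof}

\begin{pr}\label{forms}
For $0\le p\le n$, the form $\omega^p$ is a strong limit of closed forms on $M_i$, and also a strong limit of coclosed forms on $M_i$.
\end{pr}
\begin{proof}
We have $\omega^p=\omega_\PP^p+d\theta$ with $\theta=d^cu\wedge\sum_{a+b=p-1}\omega^a\wedge\omega_\PP^b$. By Lemmas \ref{variety} and \ref{lip}, both $\theta$ and $d\theta$ are bounded. For fixed $j$, the closed forms
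$$f_i^*\omega_\PP^p+d(\zeta_j\theta)$$
converge strongly to $\omega_\PP^p+\zeta_jd\theta+d\zeta_j\wedge\theta$. As $j\to\infty$, this tends to $\omega^p$ in $L^2(\Xr)$. A diagonal sequence proves the first claim. For the second, apply the Hodge star of $g_i$ to closed forms converging to $\omega^{n-p}$, and recall that $*\omega^{n-p}$ is a non-zero multiple of $\omega^p$.
\end{proof}

\section{The Kähler structure}\label{kahler}
The parallel spinors of $\Xr$ obviously produce small Dirac eigenvalues on $M_i$. The next proposition is the reason why they produce parallel spinors.

\begin{pr}\label{key}
Let $D\psi_i=\mu_i\psi_i$ on $M_i$, with $\|\psi_i\|=1$, $\mu_i\neq0$ and $\mu_i\to0$. If $\psi_i\to\psi$ strongly, then $\Pi\psi=0$.
\end{pr}
\begin{proof}
We have $\|\nabla\psi_i\|=|\mu_i|$, so $\psi$ is parallel. The $\psi_i$ are uniformly bounded by Lemma \ref{moser}, and they converge smoothly on compact subsets of $\Xr$. After passing to a subsequence, $\mu_i^{-1}\nabla\psi_i$ converges weakly to a spinor-valued $1$-form $\chi\in L^2(\Xr)$. The eigenvalue equation gives
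\begin{equation}\label{trace}
\sum_ae_a\cdot\chi_a=\psi .
\end{equation}

Apply Lemma \ref{stokes} to $\psi_i$ and to the forms of Proposition \ref{forms}, and divide by $\mu_i$. Each term is the inner product of $\mu_i^{-1}\nabla\psi_i$ with a strongly convergent sequence, so we can pass to the limit. We obtain
$$\int_{\Xr}\sum_a\Big(\langle\eta_a\cdot\chi_a,\psi\rangle+\langle\eta_a\cdot\psi,\chi_a\rangle\Big)=0,$$
both for $\eta_a=e_a\wedge\omega^p$ and for $\eta_a=e_a\lrcorner\,\omega^p$. By \eqref{cliff}, the same holds for $\eta_a=\omega^p\cdot e_a$. Since $\Pi$ is a linear combination of the $\omega^p$, it also holds with the operator $\Pi e_a$ in place of $\eta_a$. Using \eqref{trace}, this reads
$$\int_{\Xr}|\Pi\psi|^2+\int_{\Xr}\sum_a\langle\Pi(e_a\cdot\psi),\chi_a\rangle=0 .$$
Now $\Pi(e_a\cdot\psi)$ depends only on the $\Lambda^{0,1}$ component of $\psi$. That component is parallel, so it vanishes by Lemma \ref{variety}. Hence $\Pi\psi=0$.
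\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{A}]
Let $\mathcal P$ be the space of parallel spinors on $\Xr$, and let $\ell=\dim\mathcal P$. On the test space $\zeta_j\mathcal P$, the Rayleigh quotient of $D^2=\nabla^*\nabla$ on $M_i$ is at most $C\|d\zeta_j\|^2$ for $i$ large. By the min-max principle, there are orthonormal eigenspinors $\psi_i^1,\dots,\psi_i^\ell$ of $D$ whose eigenvalues $\mu_i^b$ tend to $0$.

Any subsequence has a further subsequence along which the $\psi_i^b$ converge strongly to an orthonormal basis $\psi^b$ of $\mathcal P$, and along which each $\mu_i^b$ is either always zero or never zero. In the second case, $\psi^b$ is orthogonal to $\one$ by Proposition \ref{key}. In the first case, $\psi_i^b$ is parallel. Expanding $\one$ in the basis $\psi^b$, we see that $\one$ is a limit of parallel spinors. As the subsequence was arbitrary, there are parallel spinors $\sigma_i$ on $M_i$ with $\sigma_i\to\one$ along the whole sequence.

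Fix $x\in\Xr$. The holonomy group of the spin connection of $M_i$ at $x$ fixes $\sigma_i(x)$. By the slice theorem for the compact group $\mathrm{Spin}(2n)$, the stabilizer of $\sigma_i(x)$ lies in $h_iSU(n)h_i^{-1}$ for some $h_i\to1$. So $M_i$ has a parallel $SU(n)$-structure, whose value at $x$ converges to that of $X$. Being parallel, it converges smoothly on compact subsets of $\Xr$.

Holomorphic forms on $M_i$ are parallel by Bochner's formula. If there were non-zero ones of degree $1$ or $2$ for infinitely many $i$, we could normalize them and pass to a limit, contradicting Lemma \ref{variety}. Hence, for $i$ large,
\begin{equation}\label{vanish}
H^{0,1}(M_i)=H^{0,2}(M_i)=0,
\end{equation}
and $M_i$ is projective by Kodaira's theorem.
\end{proof}

\section{The contraction}\label{contr}
We now prove parts 2 and 3 of Theorem \ref{A}. Let $E=\OO(k_1,\dots,k_r)$, with its Fubini-Study metric. We call $E$ \textbf{positive} if the $k_a$ are non-negative and not all zero. Its curvature is then positive on $\Xr$, because each projection embeds $X$.

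Put $E_i=f_i^*E$, with the pulled back metric and connection $\nabla^0$. By Proposition \ref{maps}, the curvature $F_i^0$ of $\nabla^0$ is uniformly bounded, and $(E_i,\nabla^0)$ coincides with $E$ on any compact subset of $\Xr$ for $i$ large. So we can speak of convergence of $E_i$-valued forms. Let $D^0$ be the Dirac operator twisted by $\nabla^0$. In this section, the constants and the meaning of ``$i$ large'' may depend on $E$. Only finitely many $E$ will be used.

\medskip\noindent\textbf{Step 1: Holomorphic structures}

\begin{lm}\label{hol}
There are $(0,1)$-forms $a_i$ on $M_i$, uniformly bounded and tending to $0$ in $C^\infty_{loc}(\Xr)$, such that the curvature $F_i$ of the unitary connection $\nabla=\nabla^0+a_i-\bar a_i$ has type $(1,1)$ and satisfies $|\Lambda F_i|\le C$.
\end{lm}
\begin{proof}
The form $(F_i^0)^{0,2}$ is $\db$-closed and uniformly bounded. It tends to $0$ in $C^\infty_{loc}(\Xr)$, hence also strongly. By \eqref{vanish}, there is a unique $a_i$ with
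$$\db a_i=-(F_i^0)^{0,2},\qquad\db^*a_i=0 .$$
Thus $\|\nabla a_i\|=\|Da_i\|\to0$. If $\|a_i\|$ did not tend to $0$, a subsequence of $a_i/\|a_i\|$ would converge strongly to a non-zero parallel $(0,1)$-form, contradicting Lemma \ref{variety}. So $\|a_i\|\to0$. Lemma \ref{moser} gives the uniform bound, and interior elliptic estimates give the smooth convergence.

The curvature $F_i=F_i^0+da_i-d\bar a_i$ has type $(1,1)$. By the Kähler identities, $\db^*a_i=0$ means $\Lambda\partial a_i=0$. Hence $\Lambda F_i=\Lambda F_i^0$.
\end{proof}

From now on, $E_i$ is the holomorphic line bundle with Chern connection $\nabla$. The construction commutes with tensor products and duals, since $a_i$ depends linearly on $F_i^0$. We do not know that $F_i$ is bounded. What we use is that $D=\sqrt2(\db+\db^*)$ differs from $D^0$ by a uniformly bounded endomorphism, so that Lemma \ref{moser} applies to $D$ as well.

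\medskip\noindent\textbf{Step 2: Uniform estimates}

\begin{lm}\label{grad}
Every $s\in H^0(M_i,E_i)$ satisfies $\sup|s|+\sup|\nabla s|\le C\|s\|$.
\end{lm}
\begin{proof}
Since $Ds=0$, Lemma \ref{moser} bounds $\sup|s|$. We have $\nabla^*\nabla s=\sqrt{-1}\Lambda F_i\,s$, so $\|\nabla s\|\le C\|s\|$. Regard $\bar s$ as a section of $E_i^{-1}$. The conjugate of $\nabla s$ is the $E_i^{-1}$-valued $(0,1)$-form $\beta=\db\bar s$. It satisfies $\db\beta=0$ and
$$|\db^*\beta|=|\nabla^*\nabla s|\le C\sup|s|.$$
Lemma \ref{moser}, applied to $\beta$, gives the claim.
\end{proof}

\begin{lm}\label{gap}
If $E$ is positive and $i$ is large, then $\|\db\alpha\|^2+\|\db^*\alpha\|^2\ge c\|\alpha\|^2$ for all $E_i$-valued $(0,1)$-forms $\alpha$.
\end{lm}
\begin{proof}
Otherwise, along a subsequence, there are $(0,1)$-forms $\alpha_i$ with $\|\alpha_i\|=1$ and $D^2\alpha_i=\lambda_i^2\alpha_i$, where $\lambda_i\to0$. They are uniformly bounded by Lemma \ref{moser}, which we apply to $\alpha_i$ if $\lambda_i=0$ and to the eigenspinors $\alpha_i\pm\lambda_i^{-1}D\alpha_i$ otherwise. By interior estimates, a subsequence converges smoothly on compact sets, hence strongly. The limit $\alpha$ is a bounded $E$-valued $(0,1)$-form on $\Xr$ with $\|\alpha\|=1$ and $\db\alpha=\db^*\alpha=0$.

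Let $\Theta$ be the positive definite Hermitian form on $(0,1)$-forms defined by the curvature of $E$. Since $g$ is Ricci-flat, the Bochner-Kodaira formula gives
$$\int\zeta_j^2\,\Theta(\alpha,\alpha)\le\|\db(\zeta_j\alpha)\|^2+\|\db^*(\zeta_j\alpha)\|^2\le C\|d\zeta_j\|^2\longrightarrow0 .$$
So $\alpha=0$, a contradiction.
\end{proof}

\medskip\noindent\textbf{Step 3: Transplanting sections}

\begin{pr}\label{sections}
If $E$ is positive, then for $i$ large there are isomorphisms
$$T_i:H^0(X,E)\to H^0(M_i,E_i)$$
such that, for every $s$, the sections $T_is$ converge to $s$ strongly and in $C^\infty_{loc}(\Xr)$.
\end{pr}
\begin{proof}
Let $j(i)\to\infty$ slowly. For $s\in H^0(X,E)$, the sections $s_i=\zeta_{j(i)}s$ of $E_i$ converge strongly to $s$, and $\|\db s_i\|\to0$. Let $T_is$ be the orthogonal projection of $s_i$ to $H^0(M_i,E_i)$. The non-zero eigenvalues of $\db^*\db$ on sections are also eigenvalues on $(0,1)$-forms, so Lemma \ref{gap} gives
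$$\|s_i-T_is\|\le C\|\db s_i\|\to0.$$
Thus $T_is\to s$ strongly, and smoothly on compact sets by ellipticity. In particular $T_i$ is injective for $i$ large.

Suppose that, along a subsequence, there are holomorphic sections of norm $1$ orthogonal to the image of $T_i$. By Lemma \ref{grad}, they subconverge strongly to a holomorphic section of $E$ over $\Xr$. It extends to $X$ by normality. It has norm $1$ and is orthogonal to $H^0(X,E)$, which is absurd.
\end{proof}

\medskip\noindent\textbf{Step 4: The morphism}

Let $E$ be the hyperplane bundle of one factor $\PP^{N_a}$, and let $z_0,\dots,z_{N_a}$ be the homogeneous coordinates, so that $\sum|z_b|^2=1$. The functions $\sum_b|T_iz_b|^2$ on $M_i$ are uniformly Lipschitz by Lemma \ref{grad}, and they tend to $1$ on compact subsets of $\Xr$. By Lemma \ref{small}, they tend to $1$ uniformly on $M_i$. So the sections $T_iz_b$ have no common zero.

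Doing this for each factor, we get holomorphic maps $\phi_i:M_i\to\PP$ with $\phi_i^*E=E_i$ for all $E$. They satisfy $|d\phi_i|\le C$ and converge to the inclusion in $C^\infty_{loc}(\Xr)$. Lemmas \ref{small} and \ref{variety} now give
$$\int_{M_i}\omega_i^p\wedge\phi_i^*\omega_\PP^{n-p}\longrightarrow\int_{\Xr}\omega^p\wedge\omega_\PP^{n-p}=V,$$
which is part 3 of Theorem \ref{A}. The case $p=0$ shows that $\phi_i$ is generically finite. So $L_i=\phi_i^*L$ is nef and big.

\medskip\noindent\textbf{Step 5: The image}

Regard $\PP$ as a subvariety of $\PP^N$ by the Segre embedding, and put $X_i=\phi_i(M_i)$ and $\mathcal F_i=\phi_{i*}\OO_{M_i}$. As $K_{M_i}$ is trivial, the vanishing theorems of Grauert-Riemenschneider and Kawamata-Viehweg \cite{La} give
\begin{equation}\label{KV}
H^q(\PP^N,\mathcal F_i(k))=H^q(M_i,L_i^k)=0\qquad\text{for }q,k\ge1.
\end{equation}
Since its support has dimension $n$, the sheaf $\mathcal F_i$ is $(n+1)$-regular. By Mumford's theorem, the multiplication map
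\begin{equation}\label{mult}
H^0(\PP^N,\OO(1))\otimes H^0(M_i,L_i^k)\to H^0(M_i,L_i^{k+1})
\end{equation}
is onto for all $k\ge n+1$.

Fix $k\geq1$. If $s$ is a homogeneous polynomial of degree $k$, then $\phi_i^*s\to s|_X$ strongly. So the linear maps
$$\rho_{i,k}:=T_i^{-1}\circ\phi_i^*:H^0(\PP^N,\OO(k))\to H^0(X,L^k)$$
converge to the restriction map, which is onto. Hence, for $i$ large, $\phi_i^*$ is onto in degrees $k\le n+1$, and then in all degrees by \eqref{mult}. This says that $\bigoplus_kH^0(M_i,L_i^k)$ is the homogeneous coordinate ring of $X_i$, so $\mathcal F_i=\OO_{X_i}$. Therefore $X_i$ is normal and $\phi_i:M_i\to X_i$ is birational. Since $K_{M_i}$ is trivial, so is $K_{X_i}$, and $\phi_i$ is crepant.

By \eqref{KV}, Proposition \ref{sections} and Kawamata-Viehweg vanishing on $X$, the Hilbert polynomials of $X_i$ and $X$ agree at $k=1,\dots,n+1$. So they are equal. For some $k$ depending only on this polynomial, the Hilbert scheme is embedded in a Grassmannian by sending a subscheme to the degree $k$ part of its ideal. The point corresponding to $X_i$ is $\ker\rho_{i,k}$, and it converges to the point corresponding to $X$. Hence $[X_i]\to[X]$, and Theorem \ref{A} is proved. \qed

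\section{Convergence of resolutions of deformations}\label{conv}
\subsection{Proof of Theorem \ref{B}}
It suffices to show that every subsequence has a further subsequence converging to $\overline X$, so we pass to subsequences freely. The universal family is smooth along $\Xr$, and a crepant resolution is an isomorphism over the smooth locus. So there are an exhaustion $U_i\Subset\Xr$ and embeddings $U_i\to X_i^{\mathrm{reg}}\subset M_i$ which converge smoothly to the inclusion as maps to $\PP$. We use them to regard compact subsets of $\Xr$ as subsets of $M_i$.

\medskip\noindent\textbf{Step 1: The volume forms}

\begin{lm}\label{volume}
Along a subsequence, there are holomorphic volume forms $\Omega_i$ on $M_i$ which converge in $C^\infty_{loc}(\Xr)$ to a holomorphic volume form of $X$ and satisfy $\int_{M_i}|\Omega_i\wedge\overline\Omega_i|\le C$.
\end{lm}
\begin{proof}
Let $H$ be minimal among the closed subvarieties of $\Hilb(\PP)$ that contain infinitely many terms of the sequence. Choose a resolution $T\to H$ and a simple normal crossing divisor $Z\subset T$ such that the pulled back family $\mathcal X\to T$ has a simultaneous projective resolution over $T\setminus Z$. Along a subsequence, the $[X_i]$ lift to points of $T\setminus Z$ which converge to a point $t_\infty$ over $[X]$.

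Near $t_\infty$, all fibers have rational Gorenstein singularities \cite{El}, hence canonical ones. Since $H^1(X,K_X)=0$, a generator of $K_X$ extends to a generator $\Omega$ of $K_{\mathcal X/T}$. We must show that $I(t):=\int_{X_t}|\Omega_t\wedge\overline\Omega_t|$ is bounded for $t\in T\setminus Z$ near $t_\infty$.

We first bound $I$ on a disk which meets $Z$ only at its center. This is the argument of \cite{Wa97} and of Gross's appendix to \cite{RZ}. After a base change, take a semistable resolution of the family over the disk. By inversion of adjunction \cite[Theorem 5.50]{KM98}, the form $dt\wedge\Omega$ vanishes along each exceptional component of the central fiber. So there are local coordinates with $t=z_0\cdots z_s$ and $dt\wedge\Omega=h\,dz_0\wedge\dots\wedge dz_n$, where $z_1\cdots z_s$ divides $h$. Then
$$\Omega_t=\frac{h}{z_1\cdots z_s}\,dz_1\wedge\dots\wedge dz_n$$
has a bounded coefficient, and $(z_1,\dots,z_n)$ is injective on each nearby fiber. Hence $I$ is bounded on the punctured disk.

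Now take coordinates centered at $t_\infty$ with $Z=\{t_1\cdots t_l=0\}$. Pass to a ramified cover on which the monodromies of the resolved family are unipotent, with logarithms $N_j$. The cohomology class of $\Omega_t$ can be written as
$$\exp\Big(\sum_j\frac{\log t_j}{2\pi\sqrt{-1}}N_j\Big)a(t),$$
where $a$ is meromorphic by the regularity of the Gauss-Manin connection. By Schmid's estimates \cite{Sch}, a pole of $a$ would make $I$ unbounded on a transverse disk. So $a$ is holomorphic. As $I$ is a constant multiple of the intersection pairing of this class with its conjugate, it is a finite sum
$$I(t)=\sum_\alpha b_\alpha(t)\prod_j(\log|t_j|)^{\alpha_j}$$
with real-analytic coefficients $b_\alpha$. Monomials in the logarithms are linearly independent over real-analytic germs. So the boundedness of $I$ on the disks transverse to $\{t_j=0\}$ forces $b_\alpha$ to vanish on $\{t_j=0\}$ whenever $\alpha_j>0$. Thus $|b_\alpha|\le C\min_{\alpha_j>0}|t_j|$ for $\alpha\neq 0$, and $I$ is bounded.
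\end{proof}

\medskip\noindent\textbf{Step 2: Reference metrics}

Choose $\varepsilon_i\to0$ so fast that $\varepsilon_i\omega_i\to0$ in $C^\infty_{loc}(\Xr)$, and let
$$\omega_i'=\phi_i^*\omega_\PP+\varepsilon_i\omega_i+dd^cu_i,\qquad\min u_i=0,$$
be the Ricci-flat Kähler metric given by Yau's theorem. We show, following \cite{RZ}, that $\omega_i'$ has bounded diameter and converges to $\omega$ in $C^\infty_{loc}(\Xr)$.

By \eqref{num}, $\int\omega_i'^n\to V$. By Lemma \ref{volume}, $\omega_i'^n=c_i|\Omega_i\wedge\overline\Omega_i|$ with $c\le c_i\le C$. So on compact subsets of $\Xr$, the measure $\omega_i'^n$ is uniformly comparable to a fixed smooth measure. Fix a coordinate ball $B\Subset\Xr$. The integral over $B$ of the Euclidean trace of $\omega_i'$ is at most $C\int\omega_i'\wedge\phi_i^*\omega_\PP^{n-1}\le C$. Integrating along straight segments, we find that the $\omega_i'$-distance has bounded mean on $B\times B$. So some $\omega_i'$-ball of bounded radius has volume at least $c$, and (R5) bounds the diameter.

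Put $\tau_i=\tr_{\omega_i'}\phi_i^*\omega_\PP$. Then $\tr_{\omega_i'}dd^cu_i\le n-\tau_i$, so (R3) gives $\int u_i\,\omega_i'^n\le C$. On compact subsets of $\Xr$ the $u_i$ are uniformly quasi-plurisubharmonic, so the mean value inequality bounds them there. By the Chern-Lu inequality, there is $A$ depending only on $\omega_\PP$ such that, where $\tau_i>0$,
$$\tr_{\omega_i'}dd^c(\log\tau_i-Au_i)\ge\tau_i-An .$$
The maximum principle gives $\tau_i\le Ane^{Au_i}$. Together with the bound on the volume form, this shows that the $\omega_i'$ are uniformly equivalent to $\omega_\PP$ on compact sets. By the Evans-Krylov and Schauder estimates, $u_i$ subconverges in $C^\infty_{loc}(\Xr)$.

The limit is non-negative and $\omega_\PP$-plurisubharmonic on $\Xr$. It is bounded above because $X$ is normal, and it solves the same Monge-Ampère equation as $u$, up to a constant factor. By the uniqueness statement in \cite{EGZ}, $\omega_i'\to\omega$.

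\medskip\noindent\textbf{Step 3: Convergence of the distances}

Let $d_i'$ be the distance of $\omega_i'$, and let $d$ be that of $\omega$. The total volumes converge. So, by (R1), for each $\delta>0$ there is a compact subset of $\Xr$ which is $\delta$-dense in $(M_i,d_i')$ for $i$ large.

Let $x,y\in\Xr$. Clearly $\limsup d_i'(x,y)\le d(x,y)$. For the reverse inequality, fix small balls around $x$ and $y$, and apply (R4) with $h=|d\zeta_j|$. Taking first $j$ and then $i$ large, we find a minimizing geodesic of $M_i$ which joins the two balls and along which $\int|d\zeta_j|<1$. Since $\zeta_j=1$ at its endpoints, this geodesic stays in $\operatorname{supp}\zeta_j$, where the metrics converge uniformly. Shrinking the balls gives $\liminf d_i'(x,y)\ge d(x,y)$.

So $d_i'\to d$ on $\Xr\times\Xr$, uniformly on compact sets by equicontinuity. A compact set which is $\delta$-dense in $M_i$ for all large $i$ is then also $\delta$-dense in $\Xr$. Hence $(M_i,\omega_i')\to\overline X$.

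\medskip\noindent\textbf{Step 4: Change of Kähler class}

By \eqref{num}, $\int\omega_i^p\wedge\omega_i'^{n-p}\to V$ for all $p$. Rescale $\omega_i$ by a factor tending to $1$, so that it has the same total volume as $\omega_i'$. Both metrics are Ricci-flat, so they now have the same volume form. Let $\lambda_1\le\dots\le\lambda_n$ be the eigenvalues of $\omega_i$ with respect to $\omega_i'$. Then
$$\int\sum_a\big(\lambda_a^{1/2}-\lambda_a^{-1/2}\big)^2\omega_i'^n=n\int\big(\omega_i\wedge\omega_i'^{n-1}+\omega_i'\wedge\omega_i^{n-1}-2\omega_i'^n\big)\longrightarrow0 .$$
Therefore $(\lambda_n^{1/2}-1)_+$ and $(\lambda_1^{-1/2}-1)_+$ tend to $0$ in $L^2$.

Let $d_i$ be the distance of $\omega_i$. Applying (R4) to the metric $\omega_i'$ and the first of these functions gives $\int_{M_i\times M_i}(d_i-d_i')_+\to0$. In particular some $d_i$-ball of bounded radius contains half of the volume, and (R5) bounds the diameter of $\omega_i$. We can now apply (R4) to $\omega_i$ and the second function. Altogether,
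$$\int_{M_i\times M_i}|d_i-d_i'|\longrightarrow0 .$$

Fix $\delta>0$. By (R1), there is a number $\nu$, independent of $i$, such that $\nu$ independent random points of $M_i$ are $\delta$-dense for both distances with probability at least $1/2$. The expectation of the largest value of $|d_i-d_i'|$ on pairs of these points tends to $0$. So for $i$ large there is a common $\delta$-net on which the two distances differ by at most $\delta$. Hence the Gromov-Hausdorff distance between $(M_i,\omega_i)$ and $(M_i,\omega_i')$ tends to $0$. With Step 3, this proves Theorem \ref{B}. \qed

\subsection{Proof of Theorem \ref{C}}
Here Assumption S holds for every sequence of spin manifolds, once the orientations are chosen suitably. So the condition in part 2 is necessary by Theorem \ref{A}. It is sufficient by Theorem \ref{B}, applied to the Ricci-flat metrics in the classes $\phi_i^*[\omega_\PP]+\varepsilon_iH_i$, where $H_i$ is ample on $M_i$ and $\varepsilon_i\to0$ fast enough.

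For part 1, Theorem \ref{A} and an argument by contradiction give $\varepsilon>0$ with the following property. Every closed Ricci-flat spin $2n$-manifold $M$ within distance $\varepsilon$ of $\overline X$ is Calabi-Yau, and is a projective crepant resolution $\phi:M\to X'$ of a subvariety $X'\subset\PP$ with the same Hilbert polynomial as $X$. Choose a smooth divisor $G\in|\phi^*L|$. The pair $(M,\frac12G)$ is klt, and $K_M+\frac12G$ is nef and big, with volume $2^{-n}(L|_X)^n$. By Martinelli-Schreieder-Tasin \cite{MST}, the projective klt pairs with fixed dimension and coefficients, whose log canonical class is nef and big of fixed volume, form a bounded family. The smooth members of a bounded family have finitely many diffeomorphism types. \qed

\end{document}
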